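\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage,colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\core}{\mathfrak{c}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\UConf}{\mathrm{UConf}}
\newcommand{\BSk}{\mathrm{BSk}}
\newcommand{\Sch}{\mathrm{Schur}}
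\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Fukaya categories of Hilbert schemes and Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert scheme, wrapped Fukaya category, Hecke algebra, Schur algebra, mirror symmetry}
\subjclass[2020]{Primary 53D37; Secondary 14C05, 20C08, 53D40.}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed Riemann surface of positive genus. We compute the wrapped Fukaya category of the Hilbert scheme of points on $T^*\Sigma$, twisted by a two-parameter $B$-field, over $\Z[s^{\pm1},c^{\pm1}]$. The endomorphism algebra of a product of cotangent fibers is the Hecke algebra of $\Sigma$, and the whole category consists of the perfect modules over the associated Schur algebra. In genus one this gives homological mirror symmetry for a family of Hitchin systems of every rank.
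\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{HTY}, Honda, Tian and Yuan showed that the wrapped higher-dimensional Heegaard Floer homology (HDHF) of $\kappa$ cotangent fibers of a surface $\Sigma$ of positive genus is the Hecke algebra of $\Sigma$. For the torus this is the double affine Hecke algebra (DAHA) of $\mathfrak{gl}_\kappa$. HDHF was introduced in \cite{CHT} as a substitute for the Fukaya category of a Hilbert scheme, but no Hilbert scheme enters its definition. The authors of \cite{HTY} propose relating modules over their algebra to the Fukaya category of $\Hilb^\kappa(T^*\Sigma)$. They also ask why their curve-counting variable $\hbar$ should be written as $s-s^{-1}$ \cite[Question 1.8]{HTY}. Both problems lead to the following.

\medskip
\noindent\textit{Question:} What is the wrapped Fukaya category of $\Hilb^\kappa(T^*\Sigma)$?
\medskip

We answer this for every $\kappa\geq1$ and every closed Riemann surface $\Sigma$ of genus $g>0$.

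Let $X=\Hilb^\kappa(T^*\Sigma)$. With the real part of its holomorphic symplectic form, $X$ is a Liouville manifold. Let $\D$ be the determinant of the tautological bundle. Fix $\star\in\Sigma$, and let $\D_\star$ be the line bundle of the divisor of subschemes that meet $T^*_\star\Sigma$. We work over $R=\Z[s^{\pm1},c^{\pm1}]$ and weight holomorphic curves by the $B$-field
\begin{equation}\label{eq-b}
\mathfrak b=(-s^2)^{c_1(\D)}\,(c^2)^{c_1(\D_\star)}\in H^2(X;R^\times).
\end{equation}
For a commutative $R$-algebra $R'$, let $\W(X;R')$ be the resulting $\Z$-graded wrapped Fukaya category. The untwisted category is the case $s^2=-1$, $c=1$.

An effective divisor $\bz=\sum_j\lambda_jz_j$ of degree $\kappa$ on $\Sigma$, with the $z_j$ distinct, determines a Lagrangian
\[
L_\bz=\prod_j\Hilb^{\lambda_j}(T^*_{z_j}\Sigma)\subset X,\qquad L_\bz\cong\C^\kappa .
\]
Up to isotopy it depends only on the partition $\lambda$, and we also denote it by $L_\lambda$. For a reduced divisor $\bq=q_1+\dots+q_\kappa$ it is the product of cotangent fibers studied in \cite{HTY}.

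Let $\BSk_\kappa(\Sigma)$ be the braid skein algebra of Morton and Samuelson \cite{MoS}, which is the surface Hecke algebra with coefficients in $R$; see Definition \ref{def-bsk}.

\begin{theorem}\label{thm-hecke}
The wrapped Floer cohomology of $L_\bq$ in $X$ is concentrated in degree zero, and moving $\bq$ along braids induces an isomorphism of $R$-algebras
\[
\Phi\colon \BSk_\kappa(\Sigma)\to HW(L_\bq,L_\bq).
\]
\end{theorem}

The object $L_\bq$ need not split-generate (Remark \ref{rmk-nongen}), so a larger algebra is required. Let $e_\lambda\in\BSk_\kappa(\Sigma)$ be the Hecke symmetrizer of the Young subgroup $S_\lambda$. Following the construction of Dipper and James \cite{DJ}, define the \emph{surface Schur algebra}
\begin{equation}\label{eq-schur}
\Sch_\kappa(\Sigma)=\End_{\BSk_\kappa(\Sigma)}\Big(\bigoplus_{\lambda\vdash\kappa}\BSk_\kappa(\Sigma)\,e_\lambda\Big).
\end{equation}
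Put $[m]!=\prod_{j=1}^m(1+s^2+\dots+s^{2j-2})$. Our main result is:

\begin{theorem}\label{thm-main}
The endomorphism $A_\infty$-algebra of $\bigoplus_{\lambda\vdash\kappa}L_\lambda$ is quasi-isomorphic to $\Sch_\kappa(\Sigma)$. For every commutative $R$-algebra $R'$,
\[
\Perf\W(X;R')\simeq\Perf\big(\Sch_\kappa(\Sigma)\otimes_RR'\big).
\]
If $[\kappa]!$ is invertible in $R'$, then $L_\bq$ split-generates and
\[
\Perf\W(X;R')\simeq\Perf\big(\BSk_\kappa(\Sigma)\otimes_RR'\big).
\]
\end{theorem}

\begin{center}
\begin{tabular}{|c|c|}
\hline
\emph{Parameters} & \emph{Algebra describing $\W(X;R')$}\\ \hline
arbitrary & surface Schur algebra\\ \hline
$[\kappa]!$ invertible & surface Hecke algebra (DAHA if $g=1$)\\ \hline
$s=c=1$, $\kappa!$ invertible & group algebra of $\pi_1(\Sigma)^\kappa\rtimes S_\kappa$\\ \hline
\end{tabular}
\end{center}
\medskip

Together with the main theorem of \cite{HTY}, Theorem \ref{thm-hecke} shows that for cotangent fibers HDHF does compute Floer cohomology in the Hilbert scheme.

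\begin{corollary}\label{cor-hdhf}
Let $HW(\sqcup_iT^*_{q_i}\Sigma)_c$ be the HDHF algebra of \cite{HTY}, and put $\hbar=s-s^{-1}$. The algebras $HW(\sqcup_iT^*_{q_i}\Sigma)_c\otimes_{\Z[\hbar]}\Z[s^{\pm1}]$ and $HW(L_\bq,L_\bq)$ have isomorphic $\hbar$-adic completions.
\end{corollary}

This explains the variable $s$: \emph{the number $-s^2$ is the weight of an exceptional line of the Hilbert--Chow map.} Writing $s=e^{iu/2}$, the weight is $-e^{iu}$ and $\hbar=2i\sin(u/2)$. The first formula is the change of variables in the crepant resolution conjecture for Hilbert schemes \cite{BG}.

When $g=1$, $X$ is a moduli space of parabolic Higgs bundles of rank $\kappa$ \cite{GNR,Gro}, and Theorem \ref{thm-main} gives homological mirror symmetry for it. For $s\in\C^*$ not a root of unity, let
\[
\mathcal M_s=\{(A,B)\in GL_\kappa(\C)^2\mid \operatorname{rank}(sAB-s^{-1}BA)=1\}/PGL_\kappa(\C).
\]
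This is a smooth character variety of the once-punctured torus, of dimension $2\kappa$.

\begin{corollary}\label{cor-hms}
Let $g=1$, $R'=\C$ and $c=1$.
\begin{enumerate}
\item If $s$ is not a root of unity, then $\Perf\W(X;\C)\simeq D^b\Coh(\mathcal M_s)$.
\item If $s=1$, then $\Perf\W(X;\C)\simeq D^b\Coh(\Hilb^\kappa(\C^*\times\C^*))$.
\end{enumerate}
\end{corollary}

The closest earlier results are the following. Honda, Krutowski, Tian and Yuan \cite{HKTY} extended \cite{HTY} to cotangent bundles of global quotient orbifolds. They compute the algebra of one regular fiber, on the orbifold itself and with formal parameters. Beimler, Hu, Olsen and Shende \cite{BHOS} proved mirror symmetry for the Painlev\'e character varieties, which have complex dimension two, and Jin and Yun \cite{JY} proved it for the affine Toda systems. Lekili \cite{Lek} computed the wrapped categories of neighborhoods of Kodaira fibers for all $B$-fields. For $g=1$ and $\kappa=2$, our $X$ is a finite quotient of the product of $T^*\Sigma$ with his surface of type $\widetilde D_4$. Floer theory in certain affine open subsets of Hilbert schemes is studied in \cite{MaS,ADLSZ}.

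\begin{remark}
Lekili conjectures a mirror for the Hilbert schemes of the surfaces of types $\widetilde D_4,\widetilde E_6,\widetilde E_7,\widetilde E_8$ when the exceptional line has weight $-1$, and he lists the computation for general weight as open. Theorem \ref{thm-main} and Corollary \ref{cor-hms} solve the corresponding problems for the fifth family in \cite{Gro}. We do not treat the other four families here, nor the case $g=0$.
\end{remark}

\begin{remark}
A relation between $A$-branes on Hitchin spaces and DAHA modules is proposed in \cite{GKNPS}. The appearance of a Schur algebra parallels the fact that rational Cherednik algebras quantize $\Hilb^\kappa(\C^2)$ \cite{GS,KR}, while their categories $\mathcal O$ are described by $q$-Schur algebras \cite{Rou}. Our proofs do not use these results.
\end{remark}

The proof has three ingredients.
\begin{enumerate}
\item The geodesic flow of $\Sigma^\kappa$ does not lift to $X$, but it never carries $L_\bq$ into the exceptional divisor. So the Floer cohomology of $L_\bq$ is filtered by lengths of geodesics, as in a cotangent bundle \cite{AS06,Abo}.
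\item The Hecke relation is determined by one eigenvalue and one determinant. Both can be read off from the brane structures.
\item The other $L_\lambda$ meet the exceptional divisor, and we wrap them by $C^1$-approximations of the geodesic Hamiltonian that do lift to $X$. This shows that composition with a shortest morphism $L_\bq\to L_\lambda$ is injective over every coefficient ring, which forces the answer to be \eqref{eq-schur}.
\end{enumerate}
The only holomorphic polygons that we need to count are constant. Generation by the $L_\lambda$ comes from a theorem of Ganatra, Pardon and Shende \cite{GPS2}.

\medskip
\noindent\textit{Organization:}
Section \ref{sec-fuk} sets up the Fukaya category of $X$. Section \ref{sec-geod} describes its morphism spaces in terms of geodesics. Section \ref{sec-hecke} recalls the Hecke algebra. In Section \ref{sec-phi} we construct $\Phi$ and prove Theorem \ref{thm-hecke}. In Section \ref{sec-schur} we prove Theorem \ref{thm-main} and the corollaries.

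\section{The wrapped Fukaya category of the Hilbert scheme}\label{sec-fuk}

We describe the geometry of $X$ in Section \ref{sub-X} and collect the Floer theory that we need in Section \ref{sub-floer}. A \emph{divisor} on $\Sigma$ will always mean a point of $\Sym^\kappa(\Sigma)$. The reduced divisors form the configuration space $\UConf_\kappa(\Sigma)$.

\subsection{The Liouville structure}\label{sub-X}

Give $\Sigma$ a conformal metric of curvature $0$ or $-1$. We write $q$ for a holomorphic coordinate on $\Sigma$ and $p$ for the dual fiber coordinate. Let $N=(T^*\Sigma)^\kappa$, let $\Delta\subset N$ be the big diagonal, and let $E\subset X$ be the exceptional divisor of the Hilbert--Chow map $X\to N/S_\kappa$. Thus
\[
X\setminus E=(N\setminus\Delta)/S_\kappa .
\]
The form $\sum_i dp_i\wedge dq_i$ extends to a holomorphic symplectic form on $X$, of weight one under dilation of the cotangent fibers \cite[Chapter 7]{Nak}. Hence $\alpha=\re\sum_ip_i\,dq_i$ extends to a Liouville form on $X$ whose Liouville flow is real dilation. The function
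\[
h=\Big(\sum_i|p_i|^2\Big)^{1/2},
\]
with norms taken in the metric, is continuous, proper and homogeneous of degree one on $X$. It follows that $X$ is a Liouville manifold with core $\core=h^{-1}(0)$. The function $h$ is not smooth along $E$. Our sign convention is that $\frac12|p|^2$ generates the flow $\dot q=\bar p$ on $T^*\C$.

We will use a standard chart. Let $U_m\subset\Hilb^m(\C^2)$ be the open set of ideals $(P(p),\,q-Q(p))$, where $P$ is monic of degree $m$ and $Q=\sum_{j=1}^mQ_jp^{j-1}$. If $p_1,\dots,p_m$ are the roots of $P$ and $u_j=\frac1j\sum_ip_i^j$, then
\begin{equation}\label{eq-chart}
\sum_iq_i\,dp_i=\sum_jQ_j\,du_j .
\end{equation}
So $U_m$ is the cotangent bundle of $\Sym^m(\C)$, and its zero section is the Hilbert scheme of the fiber $\{q=0\}$. In particular each $L_\bz$ is a complex Lagrangian. It is closed and dilation invariant.

\begin{lemma}\label{lem-core}
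The core $\core$ is a complex Lagrangian subvariety with one irreducible component $\core_\lambda$ for each partition $\lambda$ of $\kappa$. The Lagrangian $L_\lambda$ meets $\core$ exactly once, transversely, at a smooth point of $\core$ lying on $\core_\lambda$.
\end{lemma}

\begin{proof}
The first assertion is well known \cite[Chapters 7 and 9]{Nak}. The core consists of the subschemes supported on the zero section. By \cite{Bri}, those whose support has multiplicities $\lambda$ form an irreducible set of dimension $\kappa$, and $\core_\lambda$ is its closure. In the product of the charts $U_{\lambda_j}$, the Lagrangian $L_\lambda$ is $\{Q=0\}$ and the core is $\{u=0\}$.
\end{proof}

\subsection{Review of wrapped Floer theory}\label{sub-floer}

We use the wrapped Fukaya category of \cite{AS10,GPS1,GPS2}, with gradings and orientations as in \cite{Sei}. A \emph{brane} is an exact Lagrangian, cylindrical at infinity, with a grading, a spin structure and a trivialization of a fixed cocycle representing $\mathfrak b$. A transverse intersection point $y$ of two branes contributes a free module $o_y$ of rank one to the Floer complex. The twist by $\mathfrak b$ affects only these modules and the isomorphisms between them that polygons induce, just as spin structures do. The moduli spaces and the proofs in the cited papers are therefore unchanged; compare \cite{Sie,Lek}. We compose morphisms from left to right, like paths.

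The Grassmannian of complex Lagrangian subspaces of a complex symplectic vector space is simply connected. Hence $X$ has a canonical grading structure in which every complex Lagrangian is canonically graded, and we always use these gradings. Over $X\setminus E$ they come from the usual grading of the cotangent bundle $N$, whose fibers are complex Lagrangians.

A \emph{framing} of a complex Lagrangian $L$ is a triple $(\varpi,\vartheta,\vartheta_\star)$ of nowhere zero sections of the canonical bundle of $L$, of $\D|_L$ and of $\D_\star|_L$. It determines a spin structure and a trivialization of $\mathfrak b$. Turning one of the three sections once counterclockwise gives an automorphism of the brane, namely multiplication by
\begin{equation}\label{eq-turn}
-1,\qquad -s^2,\qquad c^2,
\end{equation}
respectively. This fixes our convention for $\mathfrak b$ versus $\mathfrak b^{-1}$. Since $L_\bz$ is contractible, it has framings, and they all give isomorphic objects.

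A \emph{slope} is a smooth positive function $k$ on $X\setminus\core$ which is homogeneous of degree one. A time-dependent Hamiltonian $G$ \emph{has slope $k$} if $G-k$ is constant outside a compact set. Its time-one map is denoted by $\phi_G$. We use the following standard facts; see \cite[Section 3]{GPS1}.
\begin{enumerate}
\item[(W1)] An isotopy of branes $K_t$ induces an isomorphism $\tau\in HW^0(K_0,K_1)$, which is homotopy invariant and multiplicative. If $K_t$ stays disjoint from $K'$ at infinity, then multiplication by $\tau$ lifts to an isomorphism $HF(K_1,K')\to HF(K_0,K')$. We use $\tau$ to identify $\phi_GK$ with $K$ in the wrapped category.
\item[(W2)] $HW(K,K')$ is the direct limit of the groups $HF(\phi_GK,K')$ over increasing slopes. The product is induced by
\[
HF(\phi_G\phi_{G'}K_0,\phi_GK_1)\otimes HF(\phi_GK_1,K_2)\to HF(\phi_G\phi_{G'}K_0,K_2).
\]
\item[(W3)] If $G$ has slope $k$ and $|\alpha(\partial_tK_t)|<k$ at infinity, then $\tau$ comes from $HF(\phi_GK_0,K_1)$. It is the continuation element of the negative isotopy $\phi_{(1-t)G}K_t$.
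\item[(W4)] If the slope of $G$ is small, then $HF(\phi_GK,K)\cong H^*(K)$, and $1$ represents the identity of $K$.
\end{enumerate}

We normalize the action $\mathcal A$ so that the differential decreases it. A triangle with inputs $y_1,y_2$ and output $y_0$ then has area $\mathcal A(y_1)+\mathcal A(y_2)-\mathcal A(y_0)$.

\begin{lemma}\label{lem-det}
Let $K_t$ be a loop of branes, each transverse to $K'$ and disjoint from it at infinity. Suppose that all intersection points have degree zero. Then the induced automorphism of $HF(K_0,K')$ has the same determinant as the holonomy of the local system $t\mapsto\bigoplus_{y\in K_t\cap K'}o_y$.
\end{lemma}

\begin{proof}
All strips have index zero. So for a given $t$ and generic $J$ they are constant, and by Gromov compactness this persists for nearby $t$. Over such an interval the isomorphism of (W1) is parallel transport of the modules $o_y$. Between consecutive intervals we change $J$. The corresponding continuation map is the identity plus terms that decrease action, so it has determinant one.
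\end{proof}

\begin{lemma}\label{lem-triangle}
Let $K_0,K_1,K_2$ be branes which are pairwise transverse and disjoint at infinity. Let $y$ be a common point which has degree zero in $CF(K_i,K_j)$ for all $i<j$. Suppose that $\ba\in CF(K_0,K_1)$ and $\bb\in CF(K_1,K_2)$ involve only generators whose action is at most that of $y$. Then the coefficient of $y$ in $\ba\bb$ is a unit times the product of its coefficients in $\ba$ and $\bb$.
\end{lemma}

\begin{proof}
The constant triangle at $y$ has area zero. So every triangle that contributes to this coefficient has area at most zero, and is that constant triangle. Its linearized operator has index zero. A kernel element is a decaying holomorphic map to $T_yX$ with linear Lagrangian boundary conditions, and it vanishes by Stokes' theorem. The triangle is therefore regular and contributes a unit. By regularity and compactness, the count is unchanged by a small perturbation removing the triple point.
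\end{proof}

\begin{proposition}\label{prop-gen}
The objects $L_\lambda$, $\lambda\vdash\kappa$, generate $\W(X;R')$.
\end{proposition}

\begin{proof}
We use \cite[Theorem 1.14]{GPS2}. Suppose that the core of a Liouville manifold is a smooth Lagrangian outside a closed set covered by manifolds of smaller dimension. For each component of the smooth part, choose an exact cylindrical Lagrangian which meets the core exactly once, transversely, in that component. The theorem says that these Lagrangians generate. The components of the smooth part of a complex variety correspond to its irreducible components, so Lemma \ref{lem-core} supplies the hypotheses.
\end{proof}

\section{The relationship between geodesics and wrapped Floer cohomology}\label{sec-geod}

Let $Y=\widetilde\Sigma^\kappa$, where $\widetilde\Sigma$ is the universal cover, and let $\Gamma=\pi_1(\Sigma)^\kappa\rtimes S_\kappa$. Then $Y$ is complete, simply connected and nonpositively curved, and $Y/\Gamma=\Sym^\kappa(\Sigma)$. A \emph{geodesic} from $\bx$ to $\bx'$ is a $\Gamma$-orbit of geodesics $[0,1]\to Y$ from a lift of $\bx$ to a lift of $\bx'$. Only finitely many have length below a given bound.

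\subsection{Admissible Hamiltonians}

A smooth $S_\kappa$-invariant function on an open subset of $N$ induces a continuous function on the corresponding open subset of $X$. We call it \emph{admissible} if the induced function is smooth. An admissible Hamiltonian generates flows on both $N$ and $X$. They cover the same flow on $N/S_\kappa$, because they do so over the dense set $X\setminus E$.

\begin{lemma}\label{lem-approx}
Let $H$ be a smooth $S_\kappa$-invariant function, possibly time-dependent.
\begin{enumerate}
\item If $H$ has compact support in $N$, then it is a $C^1$-limit on $N$ of admissible functions that equal $H$ outside any prescribed neighborhood of $\Delta\cap\operatorname{supp}H$.
\item If $H$ is defined off the zero section of $N$ and is homogeneous, then it is a $C^1_{\mathrm{loc}}$-limit of homogeneous admissible functions that equal $H$ outside any prescribed conic neighborhood of $\Delta$.
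\end{enumerate}
The same holds with $N,S_\kappa,X$ replaced by $\C^\kappa$, a Young subgroup $S_\nu$, and $\C^\kappa/S_\nu$.
\end{lemma}

\begin{proof}
(1) By a partition of unity we may work in a linear chart on which a Young subgroup permutes the factors. Stratify the chart according to which factors coincide. Suppose that $H$ is admissible near all strata of dimension less than $n$. Let $W^\circ$ be a stratum of dimension $n$; it is open in a linear subspace $W$. The points of $W$ near which $H$ is not admissible form a compact subset of $W^\circ$. Choose $\psi\in C_c^\infty(W^\circ)$ equal to $1$ near this set, and a cutoff function $\chi$ equal to $1$ near $0$. For $w\in W$ and $w'\perp W$, replace $H(w+w')$ by
\[
H(w+w')+\psi(w)\,\chi(|w'|/\epsilon)\,\big(H(w)-H(w+w')\big).
\]
Do this equivariantly for all strata of dimension $n$. For small $\epsilon$ the changes have disjoint supports, away from the smaller strata.

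By invariance the normal derivative of $H$ vanishes along $W$. So $H(w)-H(w+w')=O(|w'|^2)$, and the change is $O(\epsilon)$ in $C^1$. Near $W^\circ$ the new function is $(1-\psi(w))H+\psi(w)H(w)$. The coordinates of $w$ are the centers of mass of the clusters, which are holomorphic functions on $X$. Hence the new function is admissible near $W^\circ$, and the induction continues.

(2) Let $n$ be the degree of $H$, and choose $\psi\in C_c^\infty(\mathbb R)$ of integral one. Approximate $\psi(\log h)H$ by $H'$ as in (1), and take $\int_{\mathbb R}e^{-n\sigma}H'(q,e^\sigma p)\,d\sigma$.

The last assertion has the same proof.
\end{proof}

\subsection{The length filtration}\label{sub-length}

For a slope $k$ and $\ba\in HW(K,K')$, let $\ell_k(\ba)$ be the infimum of all $a>0$ such that $\ba$ comes from $HF(\phi_GK,K')$ with $G$ of slope $ak$. If $k\leq Ck'$, then $\ell_{k'}\leq C\ell_k$. So $\ell_k(\ba)$ has a limit as $k/h\to1$ uniformly. We call the limit the \emph{length} $\ell(\ba)$, and we write $HW^{<a}$ for the submodule of classes of length less than $a$. By (W2),
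\begin{equation}\label{eq-subadd}
\ell(\ba\bb)\leq\ell(\ba)+\ell(\bb).
\end{equation}
A path $\beta$ in $\UConf_\kappa(\Sigma)$ gives an isotopy $L_{\beta(t)}$ and hence an isomorphism $\tau_\beta$. It is defined up to a unit, depending on the framings. Since $|\alpha(\partial_tL_{\beta(t)})|\leq|\dot\beta|\,h$, (W3) gives
\begin{equation}\label{eq-taulength}
\ell(\tau_\beta)\leq\operatorname{length}(\beta).
\end{equation}

A \emph{profile with final derivative $a$} is a smooth convex function $f\colon[0,\infty)\to\mathbb R$ such that $f=0$ near $0$, $f'=a$ near infinity, and $f''>0$ wherever $0<f'<a$.

\begin{proposition}\label{prop-filt}
Let $\bx\neq\bx'$ be divisors, at least one of which is reduced. Let $f$ be a profile whose final derivative $a$ is not the length of a geodesic from $\bx$ to $\bx'$. Let $k$ be an admissible slope equal to $h$ outside a sufficiently small conic neighborhood of $E$. The following hold over any $R'$.
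\begin{enumerate}
\item The generators of $CF(\phi_{f(k)}L_\bx,L_{\bx'})$ have degree zero and correspond to the geodesics from $\bx$ to $\bx'$ of length less than $a$. Their action is a strictly increasing function of their length.
\item This complex embeds in $HW(L_\bx,L_{\bx'})$. For $b\leq a$, the generators of length less than $b$ give a basis of $HW^{<b}(L_\bx,L_{\bx'})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $L$ be one of the two Lagrangians whose divisor is reduced. It is disjoint from $E$. The geodesic flow on $N$ commutes with $S_\kappa$, so it preserves $\Delta$. Hence the cone swept out by $L\setminus\core$ in time $[-a,a]$ is closed in $X\setminus\core$ and disjoint from $E$. We require $k=h$ near this cone. A chord of $f(k)$ with an end on $L$ is then a chord of $f(h)$ in $X\setminus E$.

A geodesic of length $l$ gives one such chord, at the level $h=r$ where $f'(r)=l$. Its action is $rf'(r)-f(r)$. Geodesics in $Y$ are nondegenerate and have Morse index zero. So the chord is nondegenerate and has degree zero, by the comparison of the Maslov and Morse indices \cite{Dui,AS06}.

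(2) We may assume that $b$ is not a length. Choose a profile $f_b\leq f$ with final derivative $b$ which agrees with $f$ up to a level above all chords of length less than $b$. The continuation map from $f_b(k)$ to $f(k)$ does not increase action, and its action-preserving part counts constant solutions. So it is an isomorphism onto the span of the generators of length less than $b$. By (W1) the Floer groups do not depend on the choice of $k$ subject to the above requirement. Now let the final derivative tend to infinity, shrink the neighborhood of $E$ accordingly, and use (W2).
\end{proof}

When $\bx$ is reduced we write $\phi_{f(h)}L_\bx$ for $\phi_{f(k)}L_\bx$. It lies in $X\setminus E$.

In the situation of Proposition \ref{prop-filt}, call a geodesic $\gamma$ of length $l$ \emph{solitary} if no other geodesic with the same endpoints has length $l$. Then $HW^{<l+\epsilon}/HW^{<l}\cong R$ for small $\epsilon>0$. A class which lies in $HW^{<l+\epsilon}$ and generates this quotient is said to \emph{lead with $\gamma$}.

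\begin{lemma}\label{lem-concat}
Let $\gamma$ be a geodesic from $\bx_0$ to $\bx_2$, cut at $\bx_1$ into $\gamma_1$ and $\gamma_2$. Suppose that $\bx_0,\bx_1$ are reduced and that $\gamma,\gamma_1,\gamma_2$ are solitary. If $\ba$ leads with $\gamma_1$ and $\bb$ leads with $\gamma_2$, then $\ba\bb$ leads with $\gamma$.
\end{lemma}

\begin{proof}
Let $l_i$ be the length of $\gamma_i$, and let $f$ be a profile with final derivative slightly larger than $1$. The three Lagrangians
\[
\phi_{(l_1+l_2)f(h)}L_{\bx_0},\qquad\phi_{l_2f(h)}L_{\bx_1},\qquad L_{\bx_2}
\]
all contain the final covector $y$ of $\gamma$, scaled to the level where $f'=1$. In the three Floer complexes $y$ represents $\gamma_1$, $\gamma_2$ and $\gamma$, and in each it is the unique generator of greatest action. Apply Lemma \ref{lem-triangle}.
\end{proof}

We next fix some local notation. Let $\bz$ be a divisor of type $\lambda$, and let $v\in Y$ be a lift, with stabilizer $\Gamma_v\cong S_\lambda$. Let $2r_0$ be the distance from $v$ to the rest of its orbit. Let $U(\bz)$ be the image of the ball about $v$ of radius $r\ll r_0$. We shrink $r$ as needed.

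A geodesic or a Floer class is \emph{short} if its length is less than $r_0$. The short geodesics between points of $U(\bz)$ are those that lift to the ball, so their lengths are in fact less than $2r$. There are $|S_\lambda|$ of them between two distinct reduced divisors, and one between a reduced divisor $\bx\neq\bz$ and $\bz$. By Proposition \ref{prop-filt}, the short classes between $L_\bx$ and $L_\bz$ form a free module of rank one in each direction. Choose generators
\[
m_\bx\in HW(L_\bx,L_\bz),\qquad d_\bx\in HW(L_\bz,L_\bx),
\]
which we think of as merging and dividing the points.

Two reduced divisors $\bx,\bx'\in U(\bz)$ are joined by a path $\beta$ of reduced divisors of length less than $3r$. By \eqref{eq-subadd} and \eqref{eq-taulength}, multiplication by $\tau_\beta^{\pm1}$ preserves short classes. Hence
\begin{equation}\label{eq-m}
m_\bx\in R^\times\cdot\tau_\beta\,m_{\bx'} .
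\end{equation}
If $\bz$ is itself reduced and $\beta$ is the short geodesic from $\bx$ to $\bz$, then $\tau_\beta$ is a multiple of $m_\bx$. It is a unit multiple, since $\tau_\beta$ is invertible.

\subsection{Nonreduced divisors}

When neither divisor is reduced we have to wrap inside $E$.

\begin{proposition}\label{prop-zero}
For all divisors $\bz,\bz'$, the module $HW^*(L_\bz,L_{\bz'};R')$ is concentrated in degree zero and equals $HW^0(L_\bz,L_{\bz'};R)\otimes_RR'$.
\end{proposition}

\begin{proof}
After an isotopy we may assume that $\bz$ and $\bz'$ have disjoint supports. Let $\widetilde L,\widetilde L'\subset N$ be the unions of the cotangent fibers over the orderings of $\bz$ and $\bz'$. Let $a>0$ not be the length of a geodesic from $\bz$ to $\bz'$. Choose a profile $f$ with final derivative $a$ such that $f'(r)=r$ near each such length below $a$. The Hamiltonian $G_0=f(h)$ has finitely many chords from $\widetilde L$ to $\widetilde L'$ in $N$. We will modify $G_0$ to an admissible Hamiltonian all of whose chords in $X$ have degree zero.

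\medskip\noindent
\emph{Step 1: flattening.}
Consider one chord. It projects to geodesics $\gamma_1,\dots,\gamma_\kappa$ on $\Sigma$, of lengths $l_i>0$. Along a lift of $\gamma_i$, use the holomorphic coordinate $q_i$ on $\widetilde\Sigma$ in which $\gamma_i(t)=l_it$ and the metric is $|dq_i|$ or $|dq_i|/\cos(\im q_i)$. Put
\[
\xi_i=q_i-l_it,\qquad \eta_i=p_i-l_i,\qquad\rho=|(\xi,\eta)| .
\]
In these moving coordinates the chord is the origin, and both boundary conditions are $\xi=0$. The flow is generated by
\[
G_0-\sum_il_i\re\eta_i=\tfrac12|\eta|^2-V+\text{const},
\]
where $V=0$ if $g=1$ and $V=\frac12\sum_i\sin^2(\im\xi_i)\,|l_i+\eta_i|^2$ if $g>1$.

Let $\chi$ be a fixed cutoff function of $\log\rho/\log\epsilon$, with values in $[0,1]$, equal to $1$ for $\rho\leq\epsilon^2$ and to $0$ for $\rho\geq\epsilon$. Define $G_1$ by adding $\chi V$ to $G_0$ near every chord. Distinct chords are disjoint at each time, so $G_1$ is well defined and $S_\kappa$-invariant for small $\epsilon$.

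We claim that $G_1$ has no new chords when $\epsilon$ is small. A new chord must enter one of the tubes $\{\rho<\epsilon\}$. By Gronwall's inequality it then satisfies $\rho=O(\epsilon)$ at all times. Since $V=O(\rho^2)$ and $|d\chi|=O(1/(\rho|\log\epsilon|))$, Hamilton's equations give
\begin{gather*}
\frac{d}{dt}\re\sum_i\xi_i\eta_i\geq|\eta|^2-o(1)\rho^2,\qquad|\dot\xi|\leq|\eta|+o(1)\rho
\end{gather*}
as $\epsilon\to0$. In the first inequality we dropped the nonnegative term $(1-\chi)\sum_il_i^2(\im\xi_i)^2$, which is present when $g>1$. As $\xi(0)=\xi(1)=0$, the first inequality gives $\int|\eta|^2\leq o(1)\int\rho^2$. The second then gives $\int|\xi|^2\leq o(1)\int\rho^2$. So $\rho\equiv0$, which proves the claim. We now fix $\epsilon$.

\medskip\noindent
\emph{Step 2: the local model.}
The stabilizer of the chord is the Young subgroup $S_\nu$ that permutes equal geodesics. It is also the stabilizer of each point of the chord. Let $B=\C^\kappa_\eta/S_\nu$, with power sum coordinates $u$ as in \eqref{eq-chart}. We claim that there are smooth functions $F$ on $B$ with the following properties:
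\begin{itemize}
\item $F$ is arbitrarily $C^1$-close to $\frac12|\eta|^2$ on the unit ball of $\C^\kappa$;
\item the only critical point of $F$ on $B$ is a nondegenerate minimum, and it lies off the discriminant.
\end{itemize}

By Lemma \ref{lem-approx} there is a homogeneous approximation $F_1$ of $\frac12|\eta|^2$ which is smooth on $B\setminus\{0\}$. Let $\zeta$ be a function which vanishes near $0$, with $0\leq\zeta'\leq1$ and with $\zeta'=1$ on $[\delta,\infty)$. For small $\delta$ the function $\zeta(F_1)+\delta|u|^2$ has the first property. Its derivative along the Euler vector field is positive on $B\setminus\{0\}$, and it equals $\delta|u|^2$ near $0$. A $C^2$-small perturbation on $B$, supported near $0$, moves the minimum off the discriminant.

\medskip\noindent
\emph{Step 3: the admissible Hamiltonian.}
On the tube $\{\rho<\epsilon^2\}$ put
\[
G_{\mathrm{loc}}=G_1+F-\tfrac12|\eta|^2=F+\sum_il_i\re\eta_i+\text{const}.
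\]
This function is admissible. Fix an admissible cutoff $\psi$ supported in these tubes and equal to $1$ near the chords; a suitable smooth function of the invariant polynomials in $(\xi,\eta)$ will do. Use Lemma \ref{lem-approx} to approximate $h$ by an admissible slope $k$, and $G_1-G_0$ by a compactly supported admissible function $H$. Set
\[
G=\psi\,G_{\mathrm{loc}}+(1-\psi)\big(f(k)+H\big).
\]
Then $G$ is admissible and has slope $ak$. As the approximations improve, the flow of $G$ on $N$ converges in $C^0$ to that of $G_1$, both on compact sets and at infinity. We may therefore assume that $G$ has no chords at infinity, and that all its chords from $\widetilde L$ to $\widetilde L'$ lie in the interior of $\{\psi=1\}$.

A chord of $G$ from $L_\bz$ to $L_{\bz'}$ in $X$ has the same image in $N/S_\kappa$ as one of these. So it lies over one of the tubes. There the coordinates $(\xi,\eta)$ identify $X$ holomorphically with an open subset of $\prod_j\Hilb^{\nu_j}(\C^2)$. Both boundary conditions are the zero section of $\prod_jU_{\nu_j}=T^*B$, and the flow carries the zero section to the graph of $t\,dF$. Hence the chords are the critical points of $F$ on $B$, and their degrees are the Morse indices.

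Thus $\phi_GL_\bz$ and $L_{\bz'}$ meet transversely, in one point for each geodesic of length less than $a$. These points have degree zero and lie outside $E$. The proposition follows from (W2) on letting $a\to\infty$.
\end{proof}

From now on we write $HW$ for $HW^0$. The next result determines the integral structure of the category.

\begin{proposition}\label{prop-inj}
Let $\bz,\bz'$ be divisors and let $\bx\in U(\bz)\setminus\{\bz\}$ be reduced. For every $R'$, the map
\[
HW(L_\bz,L_{\bz'};R')\to HW(L_\bx,L_{\bz'};R'),\qquad\bb\mapsto m_\bx\bb,
\]
is injective.
\end{proposition}

\begin{proof}
We keep the setting of the previous proof. Let $\bb\neq0$, and represent it in $CF(\phi_GL_\bz,L_{\bz'};R')$ for some large $a$. Among the generators that occur in this representative, let $y$ be one of greatest action. Put $y_0=\phi_G^{-1}(y)\in L_\bz\setminus E$.

By \eqref{eq-m} we may choose $\bx$ as we like. Let $\bx$ be the divisor lying under $\phi_{\delta G_0}^{-1}(y_0)$, for small $\delta>0$. It is reduced, because the $\kappa$ covectors that make up $y_0$ are distinct. By Proposition \ref{prop-filt}, $\phi_{\delta G_0}L_\bx$ meets $L_\bz$ only at $y_0$, and this point represents $m_\bx$ up to a unit. Put
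\[
K_0=\phi_G\phi_{\delta G_0}L_\bx,\qquad K_1=\phi_GL_\bz,\qquad K_2=L_{\bz'} .
\]
All three contain $y$, and the product $y\bb\in CF(K_0,K_2;R')$ represents $m_\bx\bb$ up to a unit.

We compute the degrees in $CF(K_0,K_2)$. Since $K_0\subset X\setminus E$, we can do this in $N$. As $\delta\to0$, each component of the preimage of $\phi_{\delta G_0}L_\bx$ converges smoothly, as a graded Lagrangian, to a component of $\widetilde L$. So for small $\delta$ all the relevant chords of $G$ lie in $\{\psi=1\}$. In each tube such a component is the graph of the differential of a function $\varphi(\eta)$, and $\phi_G$ carries it to the graph of $d(\varphi+F)$. The points of $K_0\cap K_2$ are therefore critical points of functions $\varphi+F$ on $\C^\kappa$, graded by the Morse index.

At $y$ the function $\varphi$ has a nondegenerate minimum, since $y_0$ has degree zero. So does $F$, since its minimum lies off the discriminant. Hence $y$ has degree zero in $CF(K_0,K_2)$. After a small perturbation of $K_0$ away from $K_1$, the other intersection points are transverse and have nonnegative degree.

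By Lemma \ref{lem-triangle}, the coefficient of $y$ in the cocycle $y\bb$ is nonzero. There are no generators of degree $-1$, so its class in $HF(K_0,K_2;R')$ is nonzero.

It remains to see that $HF(K_0,K_2;R')$ injects into wrapped Floer cohomology. The Hamiltonians $(1-\sigma)G+\sigma G_0$, $\sigma\in[0,1]$, are smooth and $S_\kappa$-invariant on $N$, so their flows act on $X\setminus E$. Applying them to $\phi_{\delta G_0}L_\bx$ gives an isotopy from $K_0$ to $\phi_{(1+\delta)G_0}L_\bx$. It is disjoint from $K_2$ at infinity, because $k$ is $C^1$-close to $h$ and $\delta$ is small. Now apply (W1) and Proposition \ref{prop-filt}(2).
\end{proof}

\section{Hecke algebras}\label{sec-hecke}

It is convenient to let the base configuration vary in the definition of \cite{MoS}.

\begin{definition}[Morton--Samuelson]\label{def-bsk}
Let $\mathcal B$ be the quotient of the $R$-linearized fundamental groupoid of $\UConf_\kappa(\Sigma\setminus\{\star\})$ by the relations
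\begin{equation}\label{eq-rel}
T-T^{-1}=s-s^{-1},\qquad P=c^2 .
\end{equation}
Here $T$ is any counterclockwise half twist of two nearby points, and $P$ is any loop that carries one point counterclockwise around a small circle centered at $\star$. The braid skein algebra is $\BSk_\kappa(\Sigma)=\mathcal B(\bq,\bq)$.
\end{definition}

Other orientation conventions replace $s$ or $c$ by its inverse. After a perturbation, a path in $\UConf_\kappa(\Sigma)$ defines a morphism of $\mathcal B$. Up to a power of $c^2$, this morphism depends only on the homotopy class of the path in $\UConf_\kappa(\Sigma)$. So we can ignore $\star$ when we discuss the submodule spanned by a set of paths.

Place $q_1,\dots,q_\kappa$ in order along an arc that avoids $\star$. The half twists $T_1,\dots,T_{\kappa-1}$ along this arc satisfy the relations of the finite Hecke algebra of $S_\kappa$. Let $\mathrm H_\lambda$ be the finite Hecke algebra of $S_\lambda$, with its standard basis $\{T_w\}$, and let $|w|$ be the Coxeter length. Put
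\[
e_\lambda=\sum_{w\in S_\lambda}s^{|w|}T_w,\qquad[\lambda]!=\sum_{w\in S_\lambda}s^{2|w|}=\prod_j[\lambda_j]! .
\]
Comparing coefficients in the standard basis shows that
\begin{equation}\label{eq-eigen}
\{\ba\in\mathrm H_\lambda\mid T_i\ba=s\ba\text{ for all }T_i\in\mathrm H_\lambda\}=R\,e_\lambda .
\end{equation}
These are the elements $e_\lambda$ in \eqref{eq-schur}, where endomorphisms are written on the right.

\section{The monodromy map}\label{sec-phi}

In Section \ref{sub-def} we define a functor $\Phi$ from $\mathcal B$ to the cohomology category of $\W(X;R)$. In Section \ref{sub-iso} we show that it is fully faithful.

\subsection{The definition}\label{sub-def}

Choose a nowhere zero vector field on $\Sigma\setminus\{\star\}$. Pairing with it gives a linear coordinate $p$ on each cotangent fiber. An ordering of $\bx\in\UConf_\kappa(\Sigma\setminus\{\star\})$ then determines a framing of $L_\bx$. Its first two entries are
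\begin{equation}\label{eq-frame}
\varpi=dp_1\wedge\dots\wedge dp_\kappa,\qquad\vartheta=1_1\wedge\dots\wedge1_\kappa,
\end{equation}
where $1_i$ is the characteristic function of the $i$th point of the subscheme. The third entry is the canonical section of $\D_\star$.

An odd reordering replaces $(\varpi,\vartheta)$ by $(-\varpi,-\vartheta)$. We identify these two branes by $s^{-1}\tau$, where $\tau$ is induced by the half turn $(e^{\pi it}\varpi,e^{\pi it}\vartheta)$, $0\leq t\leq1$. By \eqref{eq-turn} a full turn acts by $(-1)(-s^2)=s^2$, so performing the identification twice gives the identity. By homotopy invariance, the identification commutes with moving the ordered configuration. Therefore $\beta\mapsto\tau_\beta$ is a well-defined functor $\Phi$ on the fundamental groupoid of $\UConf_\kappa(\Sigma\setminus\{\star\})$.

Let $T$ be a half twist $\bx_t$, $0\leq t\leq1$, and order $\bx_t$ continuously. By construction,
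\begin{equation}\label{eq-loop}
s^{\pm1}\Phi(T)\text{ is induced by the loop of branes }(L_{\bx_t};\,e^{\pm\pi it}\varpi,\,e^{\pm\pi it}\vartheta).
\end{equation}

To apply Lemma \ref{lem-det} we need the holonomy of $o_y$ along a loop of short chords over $U(\bz)$, where $\bz$ avoids $\star$. Use coordinates $q$ centered at the points of $\bz$ in which the metric is rotationally symmetric. We may assume that the vector field is $\partial_q$ there. The chords lift to $N\setminus\Delta$, where \eqref{eq-frame} trivializes the determinant of the vertical distribution and the pullback of $\D$. This lets us compare the framings at the two ends of a chord.

The module $o_y$ depends only on this comparison. For the trivializations of $\mathfrak b$ this is the definition. The orientation line of a point of degree zero can be computed from a definite path between the two tangent spaces, whose Cauchy--Riemann operator is invertible. It is thus determined by comparing the spin structures along that path \cite[Section 11]{Sei}. Along our chord the wrapped fiber is transverse to the vertical distribution at all positive times, and the definite paths between the two shrink to a constant at time zero. So the spin structures are compared through the vertical distribution. Together with \eqref{eq-turn}, this gives the following rule.

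\smallskip
\begin{itemize}
\item[$(*)$] \emph{If along a loop of short chords the first two sections of the framing of the source each make $n$ turns relative to those of the target, then the holonomy of $o_y$ is $s^{2n}$.}
\end{itemize}

\begin{lemma}\label{lem-eigen}
Let $\bz$ avoid $\star$, and let $T$ be a counterclockwise half twist in $U(\bz)$ based at $\bx$. Then $\Phi(T)\,m_\bx=s\,m_\bx$.
\end{lemma}

\begin{proof}
Let $\Pi(p)=\prod(p_j-p_i)$, where the product is over the pairs $i<j$ belonging to the same point of $\bz$. On $\Hilb^m(\{q=0\})$, the sections $du_1\wedge\dots\wedge du_m$ and $1\wedge p\wedge\dots\wedge p^{m-1}$ trivialize the canonical bundle and $\D$. By the Vandermonde formula, the resulting framing of $L_\bz$ is given outside $E$ by
\[
(\Pi(p)\,\varpi,\ \Pi(p)\,\vartheta).
\]
Consider the short chord from $L_{\bx_t}$ to $L_\bz$. Up to a common positive factor, its final covectors $p_i$ are the complex conjugates of the vectors $-\exp^{-1}(q_i(t))$. They trace the mirror image of the braid $T$, so the argument of $\Pi(p)$ changes by $-\pi$. Hence the framing $(e^{-\pi it}\varpi,e^{-\pi it}\vartheta)$ makes no turns relative to that of $L_\bz$. By \eqref{eq-loop}, $(*)$ and Lemma \ref{lem-det}, $s^{-1}\Phi(T)$ acts as the identity on $Rm_\bx$.
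\end{proof}

\begin{proposition}\label{prop-rel}
The functor $\Phi$ satisfies the relations \eqref{eq-rel}.
\end{proposition}

\begin{proof}
The loop $P$ bounds a disk in $\UConf_\kappa(\Sigma)$. Relative to a framing that extends over this disk, our three sections make $\pm(2-2g)$, $0$ and $1$ turns. The first number is even, so $\Phi(P)=c^2$ by \eqref{eq-turn}.

After a conjugation, we may assume that $T$ is a half twist $\bx_t$ in $U(\bz)$, where $\bz$ has type $(2,1,\dots,1)$. Choose a reduced divisor $\bx'\in U(\bz)$ off this loop. The short classes in $HW(L_{\bx_0},L_{\bx'})$ form a free module $M$ of rank two. The loop exchanges the two short chords. By Lemma \ref{lem-det}, the determinant of $s\Phi(T)$ on $M$ is minus the holonomy of $o_y$ along the doubled loop. On the doubled loop the framing $(e^{\pi it}\varpi,e^{\pi it}\vartheta)$ makes one turn relative to that of $L_{\bx'}$. So this determinant is $-s^2$, and $\Phi(T)$ has determinant $-1$ on $M$.

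By the Cayley--Hamilton theorem, $\Phi(T)^2-b\,\Phi(T)-1$ annihilates $M$ for some $b\in R$. By \eqref{eq-taulength}, $M$ contains an isomorphism. Hence $\Phi(T)^2-b\,\Phi(T)-1=0$. Applying this to $m_{\bx_0}$ and using Lemma \ref{lem-eigen} gives $b=s-s^{-1}$.
\end{proof}

\subsection{The isomorphism}\label{sub-iso}

Call a pair of distinct divisors $(\bx,\bz)$ \emph{generic} if $\bx$ is reduced and avoids $\star$, and every geodesic $\gamma$ from $\bx$ to $\bz$ is solitary and has $\gamma(t)$ reduced for $t<1$. For fixed $\bz$, almost every $\bx$ gives a generic pair. Indeed, the points of $Y$ equidistant from two lifts of $\bz$ form a null set. The nonreduced locus in $Y$ is a countable union of submanifolds of codimension two, so the geodesic cone over it from a lift of $\bz$ is also a null set.

\begin{lemma}\label{lem-lead}
Let $(\bx,\bz)$ be generic. For each geodesic $\gamma$ from $\bx$ to $\bz$, choose $t<1$ close to $1$. The classes $\Phi(\gamma|_{[0,t]})\,m_{\gamma(t)}$ form a basis of $HW(L_\bx,L_\bz)$. If $\bz$ is reduced, the classes $\Phi(\gamma)$ form a basis.
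\end{lemma}

\begin{proof}
By Proposition \ref{prop-filt}, it is enough to show that the class attached to $\gamma$ leads with $\gamma$. Lift $\gamma$ to $Y$, ending at $v$. For any other lift $v'$ of $\bz$, the function
\[
\operatorname{dist}(\gamma(\sigma),v')^2-\operatorname{dist}(\gamma(\sigma),v)^2
\]
is real analytic in $\sigma$ and nonzero at $\sigma=1$. So $\gamma|_{[\sigma,1]}$ is solitary for all but countably many $\sigma$.

Choose a fine subdivision $0=t_0<\dots<t_n=t$ for which all the $\gamma|_{[t_j,1]}$ are solitary. Each piece $\gamma|_{[t_j,t_{j+1}]}$ is the unique shortest geodesic between its endpoints. By the observation after \eqref{eq-m}, its image under $\Phi$ leads with it. Also $m_{\gamma(t)}$ leads with $\gamma|_{[t,1]}$. Now apply Lemma \ref{lem-concat} $n$ times, starting from the right. The last assertion follows from the same observation after \eqref{eq-m}.
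\end{proof}

\begin{lemma}\label{lem-local}
Let $\bz$ have type $\lambda$, and let $(\bx,\bx')$ be a generic pair of reduced divisors in $U(\bz)$ that avoid $\star$. Let $\mathcal B_U\subset\mathcal B(\bx,\bx')$ be the span of the paths in $U(\bz)$. Then the short geodesics form a basis of $\mathcal B_U$, and $\Phi$ maps $\mathcal B_U$ isomorphically onto the module of short classes. Moreover, $\mathcal B_U$ is free of rank one over $\mathrm H_\lambda$.
\end{lemma}

\begin{proof}
These paths are braids in disjoint disks about the points of $\bz$. So $\mathcal B_U$ is a cyclic $\mathrm H_\lambda$-module. (If a disk contains $\star$, first divide each closed braid by $c^{2n}$, where $n$ is its total winding number about $\star$.) Hence $\mathcal B_U$ is spanned by the following $|S_\lambda|$ paths: go almost straight from $\bx$ to a standard configuration of size comparable to $r$, perform the braid $T_w$, and go almost straight to $\bx'$. Their lengths are at most $Cr$, with $C$ independent of $r$, $\bx$ and $\bx'$.

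For small $r$, \eqref{eq-taulength} shows that $\Phi(\mathcal B_U)$ consists of short classes. By the proof of Lemma \ref{lem-lead}, the short classes form a free module on the images of the $|S_\lambda|$ short geodesics. So the composite
\[
\mathrm H_\lambda\twoheadrightarrow\mathcal B_U\to HW^{<r_0}(L_\bx,L_{\bx'})
\]
is a surjection between free $R$-modules of the same finite rank. Both maps are therefore isomorphisms.
\end{proof}

The next argument is a version of Birkhoff's curve shortening.

\begin{lemma}\label{lem-span}
If $(\bx,\bx')$ is a generic pair of reduced divisors that avoid $\star$, then the geodesics from $\bx$ to $\bx'$ span $\mathcal B(\bx,\bx')$.
\end{lemma}

\begin{proof}
Call a path \emph{bad} if it is not in the span of the geodesics. Suppose that bad paths exist, and let $a>0$ be the infimum of their lengths. Choose bad paths $\beta_j$ of constant speed whose lengths tend to $a$, and lift them to $Y$ with a common initial point. After passing to a subsequence, they converge uniformly to an $a$-Lipschitz path $\beta$.

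Fix $t\in(0,1)$. Let $v=\beta(t)$ and let $\bz$ be its image. Take $\delta>0$ so small that $\beta([t-\delta,t+\delta])$ lies in the ball defining $U(\bz)$. Since $\Gamma_v$ fixes $v$,
\begin{equation}\label{eq-short}
\operatorname{dist}\big(\beta(t-\delta),\,w\beta(t+\delta)\big)\leq2a\delta\qquad\text{for all }w\in\Gamma_v .
\end{equation}
Suppose that all these inequalities are strict. Perturb $\beta_j$ slightly so that its values at $t\pm\delta$ form a generic pair. By Lemma \ref{lem-local}, $\beta_j$ is a linear combination of the paths obtained by replacing $\beta_j|_{[t-\delta,t+\delta]}$ with a short geodesic. For large $j$ these paths all have length less than $a$, so none is bad. This contradicts the badness of $\beta_j$.

Thus equality holds in \eqref{eq-short} for some $w$. This means that $\beta|_{[t-\delta,t]}$ followed by $w\beta|_{[t,t+\delta]}$ is a geodesic of speed $a$.

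Near time $0$ the stabilizers are trivial, so there $\beta$ agrees with a geodesic $\gamma\colon[0,1]\to Y$. We claim that $\beta$ and $\gamma$ project to the same path in $Y/\Gamma$. Suppose that their projections agree up to a time $t<1$. Both are geodesics on $[t-\delta,t]$, and $\Gamma$ is countable, so $\gamma=w'\beta$ on this interval for a single $w'\in\Gamma$. Then $\gamma=w'w\beta$ on $[t,t+\delta]$, which proves the claim.

So $\beta$ projects to a geodesic from $\bx$ to $\bx'$. By genericity this geodesic lies in $\UConf_\kappa(\Sigma)$, and $\beta_j$ is homotopic to it there for large $j$. Then $\beta_j$ is not bad, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hecke}]
Concentration in degree zero is a case of Proposition \ref{prop-zero}. By Proposition \ref{prop-rel}, $\Phi$ is a functor on $\mathcal B$. For a generic pair, Lemmas \ref{lem-span} and \ref{lem-lead} show that
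\[
\Phi\colon\mathcal B(\bx,\bx')\to HW(L_\bx,L_{\bx'})
\]
takes a spanning family to a basis. It is therefore bijective. All objects of $\mathcal B$ are isomorphic, so the same holds for the pair $(\bq,\bq)$.
\end{proof}

\section{Schur algebras and mirror symmetry}\label{sec-schur}

We use $\Phi$ to identify $\mathrm H=\BSk_\kappa(\Sigma)$ with $HW(L_\bq,L_\bq)$. For each partition $\lambda$, slide consecutive blocks of points of $\bq$ together along the chosen arc, to obtain a divisor $\bz$ of type $\lambda$. We take $L_\lambda=L_\bz$. Stopping just before the end identifies $\bq$ with a reduced divisor $\bx\in U(\bz)$, and turns $m_\bx$ and $d_\bx$ into classes
\[
m_\lambda\in HW(L_\bq,L_\lambda),\qquad d_\lambda\in HW(L_\lambda,L_\bq).
\]
For $\lambda=(1^\kappa)$ we take $L_\lambda=L_\bq$ and $m_\lambda=d_\lambda=1$. By Lemma \ref{lem-local}, $\mathrm H_\lambda$ embeds in $\mathrm H$. By Lemma \ref{lem-eigen},
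\begin{equation}\label{eq-em}
T_im_\lambda=s\,m_\lambda\quad(T_i\in\mathrm H_\lambda),\qquad e_\lambda m_\lambda=[\lambda]!\,m_\lambda .
\end{equation}

\begin{lemma}\label{lem-md}
After rescaling $d_\lambda$ by a unit, we have
\[
m_\lambda d_\lambda=e_\lambda,\qquad d_\lambda m_\lambda=[\lambda]!\cdot\mathrm{id}_{L_\lambda}.
\]
Moreover $HW(L_\bq,L_\lambda)=\mathrm H\,m_\lambda$, and right multiplication by $d_\lambda$ is an isomorphism from this module to $\mathrm H\,e_\lambda$.
\end{lemma}

\begin{proof}
The class $m_\bx d_\bx$ has length less than $2r$. Composing it with a short geodesic to a generic $\bx'\in U(\bz)$ and applying Lemma \ref{lem-local}, we see that $m_\lambda d_\lambda\in\mathrm H_\lambda$. By \eqref{eq-em} and \eqref{eq-eigen}, it equals $b\,e_\lambda$ for some $b\in R$. By Proposition \ref{prop-filt}, $d_\lambda$ is nonzero modulo every maximal ideal of $R$. By Proposition \ref{prop-inj}, so is $m_\lambda d_\lambda$. Hence $b$ is a unit, and we rescale to make $b=1$.

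The class $d_\lambda m_\lambda=d_\bx m_\bx$ also has length less than $2r$. Since $L_\lambda$ is contractible, (W4) shows that it is a scalar $b'$ when $r$ is small. Then
\[
b'm_\lambda=m_\lambda d_\lambda m_\lambda=e_\lambda m_\lambda=[\lambda]!\,m_\lambda ,
\]
so $b'=[\lambda]!$.

Lemma \ref{lem-lead} and \eqref{eq-m} show that $HW(L_\bq,L_\lambda)$ is free over $R$ and is generated by $m_\lambda$ over $\mathrm H$. Right multiplication by $d_\lambda$ maps it onto $\mathrm H\,e_\lambda$. This map is injective, because following it by $m_\lambda$ gives multiplication by $[\lambda]!\neq0$.
\end{proof}

\begin{proposition}\label{prop-schur}
For all $\lambda,\mu$, composition gives an isomorphism
\[
HW(L_\lambda,L_\mu)\to\Hom_{\mathrm H}\big(HW(L_\bq,L_\lambda),\,HW(L_\bq,L_\mu)\big).
\]
\end{proposition}

\begin{proof}
Injectivity follows from Proposition \ref{prop-inj}. Let $\varphi$ be an element of the right-hand side. Since $m_\lambda$ generates the source of $\varphi$, we need to find $\bb$ with $m_\lambda\bb=\varphi(m_\lambda)$. The class $\bb'=d_\lambda\varphi(m_\lambda)$ satisfies
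\[
m_\lambda\bb'=e_\lambda\varphi(m_\lambda)=\varphi(e_\lambda m_\lambda)=[\lambda]!\,\varphi(m_\lambda).
\]
Apply Propositions \ref{prop-zero} and \ref{prop-inj} with $R'=R/([\lambda]!)$. They show that $\bb'=[\lambda]!\,\bb$ for some $\bb$. As $HW(L_\bq,L_\mu)$ is free over the domain $R$, we can cancel $[\lambda]!$ and obtain $m_\lambda\bb=\varphi(m_\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Lemma \ref{lem-md} and Proposition \ref{prop-schur} give an isomorphism of algebras
\[
\bigoplus_{\lambda,\mu}HW(L_\lambda,L_\mu)\cong\Sch_\kappa(\Sigma).
\]
By Proposition \ref{prop-zero}, the endomorphism $A_\infty$-algebra of $\bigoplus_\lambda L_\lambda$ over $R'$ has cohomology $\Sch_\kappa(\Sigma)\otimes_RR'$, concentrated in degree zero. It is therefore quasi-isomorphic to this algebra. The first equivalence now follows from Proposition \ref{prop-gen}.

If $[\kappa]!$ is invertible in $R'$, then so is every $[\lambda]!$. By Lemma \ref{lem-md}, each $L_\lambda$ is then a direct summand of $L_\bq$. So $L_\bq$ split-generates, and the second equivalence follows from Theorem \ref{thm-hecke} and Proposition \ref{prop-zero}.
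\end{proof}

\begin{remark}\label{rmk-nongen}
Some hypothesis is needed for $L_\bq$ to split-generate. Let $\kappa=2$, $R'=\C$, $s^2=-1$ and $c=1$, so that $\mathfrak b$ is trivial. The component $\core_{(2)}=\mathbb P(T\Sigma\oplus T^*\Sigma)$ of the core is a closed exact complex Lagrangian. It is spin, being the projectivization of a bundle of even degree, so it defines a nonzero object. It lies in $E$, which the Lagrangians $\phi_{f(h)}L_\bq$ never meet. Hence $HW^*(L_\bq,\core_{(2)})=0$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor-hdhf}]
Let $\mathrm H_\kappa(\Sigma)$ be the $\Z[\hbar,c^{\pm1}]$-algebra defined like $\BSk_\kappa(\Sigma)$, with $\hbar$ in place of $s-s^{-1}$. By \cite[Theorem 1.4]{HTY}, the HDHF algebra is its extension of scalars to $\Z[[\hbar]]$. By Theorem \ref{thm-hecke}, $HW(L_\bq,L_\bq)$ is its extension of scalars to $\Z[s^{\pm1}]$. So the two algebras in the statement agree, compatibly, modulo every power of $\hbar$.
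\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-hms}]
In both cases $[\kappa]!\neq0$. By Theorem \ref{thm-main}, the Fukaya category is equivalent to $\Perf(\BSk_\kappa(T^2)\otimes_R\C)$.

(1) By \cite{MoS}, $\BSk_\kappa(T^2)$ is the DAHA of $\mathfrak{gl}_\kappa$ with Hecke parameter $s$ and quantization parameter $c^{-2}$. For $c=1$ and $s$ not a root of unity, Oblomkov \cite{Obl} proved that its center is the coordinate ring of the smooth irreducible affine variety $\mathcal M_s$, and that the DAHA is the endomorphism algebra of a nonzero vector bundle on $\mathcal M_s$. It is thus Morita equivalent to $\C[\mathcal M_s]$.

(2) For $s=c=1$ the algebra is $\C[\pi_1(T^2)^\kappa\rtimes S_\kappa]$. Its perfect modules form the bounded derived category of $S_\kappa$-equivariant coherent sheaves on $(\C^*\times\C^*)^\kappa$. By \cite{BKR,Hai}, this is equivalent to $D^b\Coh(\Hilb^\kappa(\C^*\times\C^*))$.
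\end{proof}

\end{document}
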